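\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{abstract}
Given a finite extension of the function field of a quasi-excellent surface, we construct a regular model of the surface whose normalisation in the extension has only toric singularities. Thus the theorem underlying Jung's method holds for wildly ramified and inseparable covers, in equal or mixed characteristic. In positive characteristic, Piltant had obtained this along a single valuation, for extensions which are defectless or of degree $p$. Our result holds in any dimension over the points of codimension at most two. We also prove that a finite group acting on a surface acts on a regular model whose quotient has toric singularities, and obtain a destackification of wild orbifold surfaces.
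\end{abstract}
\title{Jung's theorem for wild covers in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}
Let $X$ be a smooth complex surface, and $L$ a finite extension of its function field. By a theorem going back to Jung \cite{Jung}, the normalisation of $X$ in $L$ has only cyclic quotient singularities once finitely many points have been blown up in $X$: it suffices to arrange that the branch curve has normal crossings. The argument extends to tame covers, but breaks down for wild ones. Indeed Abhyankar \cite{Abh-ram} found that in characteristic $p$ a cover branched along a normal crossing divisor may even have non-solvable local Galois groups. This leaves the question of whether Jung's conclusion can still be reached, by blowing up further.

Piltant \cite{Piltant} studied the local form of this question, in which a valuation of $L$ is fixed and only its centre is required to become a toric singularity. He solved it when the extension of valued fields is defectless, or has degree $p$. Purely inseparable covers of degree $p$ can be treated using Giraud's normal form \cite{Giraud}. To our knowledge the general case has remained open, even along one valuation. One cannot hope to settle it by putting the morphism in monomial form, since Cutkosky \cite{Cut-counter} has shown that the defect may prevent this.

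We prove in Theorem~\ref{th:jung} that the answer is positive, globally and with no condition on the extension or on the residue fields: \emph{every integral quasi-excellent surface has a regular model whose normalisation in $L$ has toric singularities}. This includes the case of arithmetic surfaces, that is, of models of a finite cover of curves over a local or global field (see \cite{LL} for that setting). In higher dimension, the same conclusion holds over the points of codimension at most two.\\

Our proof relies on Lipman's theorem \cite{Lip78}, and so does not give a new way of resolving surfaces. We do not use the resolution theorems in arbitrary dimension announced in December 2026 (as stated in \cite[\S1]{CD}). Already for surfaces, the difficulty is not the existence of resolutions: a resolution of the cover is no longer finite over the base, and blowing up the base to restore finiteness creates new singularities on the cover. For a recent use of Jung's method in large characteristic, see \cite{PS}.\\

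Here is the plan of the text. Section~\ref{sect:conventions} collects the facts on toric singularities and on surfaces that we need.

Section~\ref{sect:jung} contains the main theorem, which is reduced there to a statement about two-dimensional local rings by the localisation argument of \cite{Haution}.

That statement is proved in Section~\ref{sect:local}. The branch locus plays no role. We fix a resolution $Y$ of the cover, and give normal crossings to the divisor $\Delta$ defined by the coefficients of the minimal polynomials of finitely many functions on $Y$. Over the nodes of $\Delta$, a toric subdivision is enough. (This is a birational counterpart of the fact that skeleta of Berkovich spaces have piecewise linear inverse images \cite{Ducros}.) The cover need not be monomial over the other points of $\Delta$. But there it dominates $Y$, and all its exceptional curves through a given point induce the same valuation on the base. We show in Lemma~\ref{lemm:key} that this forces the singularity to be toric. The procedure used in that lemma is a form of the Newton--Puiseux algorithm, familiar from the study of sandwiched singularities \cite{Spivakovsky}.

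In Section~\ref{sect:quotients} we exchange the roles of the two fields, making the cover regular and the base toric. Along a single valuation, and for surfaces over an algebraically closed field, results of this kind are due to Abhyankar \cite{Abh-book} and to Cutkosky and Piltant \cite{CP}.

In Section~\ref{sect:stacks} we modify a smooth Deligne--Mumford surface into a smooth stack whose coarse space is smooth. For tame stacks such a destackification was constructed by Bergh \cite{Bergh} and by Bergh and Rydh \cite{BR}, functorially and in all dimensions. Here the stabilisers are arbitrary.

\section{Notation and recollections}
\label{sect:conventions}

\subsection{Schemes}
Schemes are assumed to be separated and noetherian. If $X$ is integral and $L$ is a finite extension of its function field, we write $X_L$ for the normalisation of $X$ in $L$. It is finite over $X$ when $X$ is quasi-excellent. The maximal ideal of a local ring $A$ is denoted by $\m_A$. We abbreviate ``strict normal crossing'' to \emph{snc}. A \emph{node} of an snc divisor on a regular surface is a point lying on two of its components, and \emph{parameters at the node} are local equations of these components.

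\subsection{Toric singularities}
\label{conv:toric}
Let $R$ be a regular local ring of dimension two, with regular parameters $x,y$. A \emph{monomial} is an element $x^iy^j$ with $i,j\in \Zz$. A \emph{cone} is a rational polyhedral cone in the quadrant $\Rr_{\geq 0}^2$, and we identify a ray with its primitive integral vector. Every non-zero element of $R[1/xy]$ is a finite sum of distinct monomials multiplied by units of $R$. For a ray $\rho=(a,b)$, the minimum of $ai+bj$ over the monomials of such a sum defines a discrete valuation $v_\rho$. For a cone $\tau$, we put
\[
R_\tau=\{f\in R[1/xy] \mid v_\rho(f)\geq 0 \text{ for all rays } \rho\subset \tau\}.
\]
This ring is generated as an $R$-module by the monomials it contains. The following facts are standard (see \cite{Kato} for the general theory).
\begin{enumerate}[label=(T\arabic*), ref=(T\arabic*)]
\item \label{T:curves} The ring $R_\tau$ is normal and of finite type over $R$. The components of $\{xy=0\}$ in $\Spec R_\tau$ correspond to the extremal rays $\rho$ of $\tau$, and their valuations are the $v_\rho$. We call them the \emph{boundary curves}, and denote them by $C_\rho$.

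\item \label{T:blowup} A sequence of blow-ups of nodes of the total transform of $\{xy=0\}$ corresponds to a subdivision of the quadrant, and the resulting scheme is covered by the $\Spec R_\tau$, for $\tau$ in the subdivision. If all nodes are blown up sufficiently many times, any given ray occurs. In particular, for a ray $\rho$ the scheme $\Spec R_\rho$ and its boundary curve are regular.

\item \label{T:vertex} If $\tau$ has two extremal rays $\rho,\rho'$, the monomials $\neq 1$ in $R_\tau$ generate a maximal ideal, the \emph{vertex}. Its complement is $\Spec R_\rho\cup \Spec R_{\rho'}$.
\end{enumerate}
A local ring will be called \emph{toric} if it is regular, or is the local ring of some $R_\tau$ at its vertex. A scheme \emph{has toric singularities} if all its local rings are toric. Such rings are toric singularities in the sense of \cite{Kato}. For a surface over an algebraically closed field $k$, their completions are the cyclic quotient singularities $k[[s,s']]^{\mu_n}$, where $n$ may be divisible by the characteristic.

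\subsection{Germs}
\label{conv:germs}
In local statements, $\Lambda$ denotes a quasi-excellent normal local domain of dimension two, with maximal ideal $\m$ and fraction field $K$, and $L$ denotes a finite extension of $K$. The ring $\Lambda$ is Cohen--Macaulay, hence universally catenary.

A \emph{germ of $L$} is a normal local domain with fraction field $L$, which dominates $\Lambda$, is essentially of finite type over $\Lambda$, and has residue field finite over $\Lambda/\m$. It has dimension two by the dimension formula. An \emph{exceptional prime} of a germ is a prime of height one containing $\m$. Zariski's main theorem gives the following.
\begin{enumerate}[label=(G\arabic*), ref=(G\arabic*)]
\item \label{G:zmt} If a germ $A$ of $L$ dominates a germ $B$ of $L$, and no height one prime of $A$ contains $\m_B$, then $A=B$.

\item \label{G:over} If a germ $A$ of $L$ dominates a germ $B$ of $K$, and no height one prime of $A$ contains $\m_B$, then $A$ is a localisation of the integral closure of $B$ in $L$.
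\end{enumerate}
In the situation of \ref{G:over} we say that $A$ \emph{lies over} $B$. By going-down, the height one primes of $B$ are then exactly the contractions of those of $A$, and therefore $B=A\cap K$.

\subsection{Models}
\label{conv:models}
A \emph{model of $L$} is a normal integral proper $\Lambda$-scheme $Y$ with function field $L$. Its local rings at closed points are germs, which we call the \emph{germs of $Y$}. The curves in its closed fibre are called \emph{exceptional}. A finite set $\Gc\subset L^\times$ is a \emph{set of coordinates} for $Y$ if $Y$ is covered by affine open subschemes whose rings are generated over $\Lambda$ by elements of $\Gc$.
\begin{enumerate}[label=(G\arabic*), ref=(G\arabic*), start=3]
\item \label{G:coord} Let $\Gc$ be a set of coordinates for $Y$, and $A$ a germ of a finite extension of $L$. If $A$ contains $g$ or $g^{-1}$ for each $g\in \Gc$, then $A$ dominates a germ of $Y$.
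\end{enumerate}
Indeed a valuation ring $W$ dominating $A$ contains the ring of one of these affine subschemes, by properness. An element $g\in \Gc\cap W$ lies in $A$, since otherwise $g^{-1}\in \m_A\subset \m_W$.

\subsection{Resolution of surfaces}
\label{conv:res}
We will use the following results.
\begin{enumerate}[label=(R\arabic*), ref=(R\arabic*)]
\item \label{R:res} An excellent normal surface becomes regular after finitely many steps, each of which consists in blowing up the singular points and normalising \cite{Lip78}. By blowing up closed points of an excellent regular surface, one can dominate a given modification, make a given non-zero ideal invertible, and make the preimage of a given nowhere dense closed subset an snc divisor \cite[Chapter ``Resolution of Surfaces'']{Stacks}. When a finite group preserves the data, this can be done equivariantly, by blowing up whole orbits.

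\item \label{R:neg} The intersection matrix of the exceptional curves of a regular model is negative definite \cite[Lemma~14.1]{Lip69}.

\item \label{R:union} The union of an infinite sequence of two-dimensional regular local rings, each a quadratic transform of the previous one, is a valuation ring \cite[Lemma~12]{Abh-val}.
\end{enumerate}
We say that a model $Y$ is \emph{good} if it is regular, the ideal $\m\Oc_Y$ is invertible, and the reduced closed fibre is an snc divisor. By \ref{R:res}, every model is dominated by a good one.

\section{Jung's theorem in codimension two}
\label{sect:jung}

\begin{theorem}
\label{th:jung}
Let $X$ be an integral quasi-excellent scheme, and $L_1,\dots,L_n$ finite extensions of its function field. There is a projective birational morphism $\widetilde{X}\to X$, with $\widetilde{X}$ normal, such that over every point of codimension $\leq 2$ of $X$:
\begin{enumerate}[label=(\roman*)]
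\item the scheme $\widetilde{X}$ is regular,
\item the local rings of each of the schemes $\widetilde{X}_{L_i}$ are toric.
\end{enumerate}
\end{theorem}
\begin{proof}
The codimension of a point of the normalisation of $X$ is at most that of its image, so we may take $X$ normal. Let $Z\subset X$ be the union of the singular locus of $X$ and of the images of the singular loci of the $X_{L_i}$. It is closed by quasi-excellence, and has no point of codimension $\leq 1$ by normality. Its points of codimension two are therefore among its generic points, and form a finite set $\Sigma$.

For $s\in \Sigma$, we apply Proposition~\ref{prop:local} below to $\Lambda=\Oc_{X,s}$. This gives a good model $V_s$ whose normalisation in each $L_i$ has toric singularities. By Lemma~\ref{lemm:ideal} (with $L=K$), it is the normalised blow-up of an ideal $I_s\subset \Oc_{X,s}$ primary to the maximal ideal.

We extend these ideals to $X$ as in the proof of \cite[Theorem~2.1]{Haution}. Let $\Ic\subset \Oc_X$ be the ideal of the scheme-theoretic image of $\coprod_{s\in \Sigma}\Spec (\Oc_{X,s}/I_s)$. A point of $\Sigma$ specialises to no other point of codimension $\leq 2$. Hence $\Ic_s=I_s$ for $s\in \Sigma$, and $\Ic$ is the unit ideal at the remaining points of codimension $\leq 2$, all of which lie outside $Z$. Let $\widetilde{X}$ be the normalised blow-up of $\Ic$. Blowing up and normalising commute with localisation. So $\widetilde{X}$ restricts to $V_s$ over $\Spec \Oc_{X,s}$ for $s\in \Sigma$, and is isomorphic to $X$ outside $Z$. The theorem follows.
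\end{proof}

\begin{corollary}
\label{cor:surface}
Let $X$ be an integral regular excellent scheme of dimension two, and $L$ a finite extension of its function field. There is a sequence of blow-ups of closed points $\widetilde{X}\to X$ such that $\widetilde{X}_L$ has toric singularities.
\end{corollary}
\begin{proof}
A proper birational morphism of regular surfaces is a composite of blow-ups of closed points \cite[Chapter ``Resolution of Surfaces'']{Stacks}.
\end{proof}

Passing to the centres of a valuation, we obtain the solution of the problem studied in \cite{Piltant}, whatever the defect and the degree.

\begin{corollary}
Let $R$ be an excellent regular local ring of dimension two, $L$ a finite extension of its fraction field, and $W$ a valuation ring of $L$ dominating $R$. Then $W$ dominates an iterated quadratic transform $R'$ of $R$ such that the integral closure of $R'$ in $L$, localised at the centre of $W$, is toric.
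\end{corollary}

\begin{remark}
In Corollary~\ref{cor:surface} one cannot require $\widetilde{X}_L$ to be regular, even for cyclic covers of complex surfaces \cite{Abh-simult}.
\end{remark}

\begin{lemma}
\label{lemm:ideal}
Assume that the extension $L/K$ is normal, and let $Y$ be a good model of $L$ on which $G=\Aut(L/K)$ acts. Then $Y=V_L$, where $V$ is the normalised blow-up of an $\m$-primary ideal of $\Lambda$.
\end{lemma}
\begin{proof}
By \ref{R:neg} there is an effective exceptional divisor $E$ on $Y$ such that $-E$ is ample. Replacing it with the sum of its conjugates, we may assume that it is $G$-invariant. Given a closed point $z\in Y$, there are an integer $c>0$ and a section $f$ of $\Oc_Y(-cE)$ vanishing at no point of the orbit of $z$. The norm of $f$ is a power of the product of its $G$-conjugates. It lies in $\Lambda$, and generates $\Oc_Y(-c[L:K]E)$ at $z$. By quasi-compactness, there is thus an integer $N>0$ such that the $\m$-primary ideal $I=\Lambda\cap H^0(Y,\Oc_Y(-NE))$ generates $\Oc_Y(-NE)$. Since this sheaf is ample, the resulting morphism from $Y$ to the blow-up of $I$ is finite.
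\end{proof}

\section{Covers of two-dimensional local schemes}
\label{sect:local}
We use the notation of \ref{conv:germs}.

\begin{proposition}
\label{prop:local}
Let $L_1,\dots,L_n$ be finite extensions of $K$. There is a good model $X$ of $K$ with the following properties, for each $L\in\{L_1,\dots,L_n\}$.
\begin{enumerate}[label=(\roman*), ref=(\roman*)]
\item \label{loc:toric} The scheme $X_L$ has toric singularities.

\item \label{loc:curve} Let $A$ be the local ring of $X_L$ at a singular point, and $D$ an exceptional curve of $X$ through the image of this point. The reduced preimage of $D$ in $\Spec A$ is a boundary curve.
\end{enumerate}
\end{proposition}
\begin{proof}
We write the proof for one field $L$. The construction involves a finite set of elements of $K$, and then a finite set of rays. For several fields, one takes the union of the corresponding sets at each of these two stages.

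Let $Y$ be a good model of $L$. Let $\Gc\subset L^\times$ be a finite set containing a set of coordinates for $Y$, and parameters at each node of its closed fibre. Let $\Fc\subset K^\times$ be the set of non-zero coefficients of the minimal polynomials over $K$ of the elements of $\Gc$. By \ref{R:res}, there is a good model $X_1$ of $K$ with an snc divisor $\Delta_1$ containing the closed fibre and all zeros and poles of the elements of $\Fc$.

Next, let $Y'$ be a regular model of $L$ mapping to $X_1$, on which the preimage of $\Delta_1$ is an snc divisor. Choose parameters $u,v$ at each node $q$ of $\Delta_1$. Each of the finitely many curves of $Y'$ contracted to $q$ determines a ray, spanned by the pair of orders of $u$ and $v$ along that curve. Using \ref{T:blowup}, let $X\to X_1$ be a sequence of blow-ups of nodes such that all these rays occur in the corresponding subdivisions. Let $\Delta\subset X$ be the reduced preimage of $\Delta_1$.

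The model $X$ is good, and $X_L$ is regular at its non-closed points. Let $A$ be a germ of $X_L$, lying over the local ring $P$ of $X$ at a closed point $\xi$. We distinguish two cases.\\

\emph{The point $\xi$ is not a node of $\Delta$.} Let $u\in P$ be an equation of $\Delta$. Then $\Fc\subset P^\times u^{\Zz}$. By Lemma~\ref{lemm:newton} below, each element of $\Gc$ has a positive power in $A^\times u^{\Zz}$, and by \ref{G:coord} the ring $A$ dominates a germ $R$ of $Y$.

If $R$ is not at a node of the closed fibre, the ideal $\m R$ is generated by a power of a regular parameter. Otherwise let $x,y\in \Gc$ be the parameters at this node. They lie in $\m_A$, so that $x^c/y^a$ is a unit of $A$ for some $a,c>0$. Since $\m R$ is generated by a monomial, Lemma~\ref{lemm:ray} provides a regular germ $R'$ dominated by $A$, such that $\m R'$ is generated by a power of a regular parameter.

The exceptional primes of $A$ all contract to the prime $uP$, hence induce the same valuation ring of $K$. Lemma~\ref{lemm:key} now yields \ref{loc:toric} and \ref{loc:curve} for $A$.\\

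\emph{The point $\xi$ is a node of $\Delta$.} It lies over a node $q$ of $\Delta_1$, with parameters $u,v$, and is the vertex of a two-dimensional cone $\sigma$ of the subdivision. There are parameters $u',v'$ at $\xi$ which are monomials in $u,v$, and whose exponents span the dual cone of $\sigma$.

Let $W$ be a valuation ring of $L$ dominating $A$, whose residue field is algebraic over $\Lambda/\m$. It dominates a germ $R$ of $Y'$, which in turn dominates $\Oc_{X_1,q}$. For suitable regular parameters $x,y$ of $R$, we have
\[
u\in R^\times x^ay^b \quad \text{and} \quad v\in R^\times x^cy^d.
\]
Define $\varphi(\alpha,\beta)=(a\alpha+b\beta,c\alpha+d\beta)$, and let $\tau$ be the set of points of the quadrant mapped into $\sigma$ by $\varphi$. Up to units of $R$, the elements $u',v'$ are monomials in $x,y$, and the dual cone of $\tau$ is spanned by the exponents of $x,y,u',v'$. Thus $R_\tau$ is the integral closure of $R[u',v']$, and is contained in $W$. Let $B$ be the localisation of $R_\tau$ at the centre of $W$. It is a toric germ. It dominates $P$, and hence also $A$, since it is normal and dominated by $W$.

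We claim that no height one prime of $B$ contains both $u'$ and $v'$. Such a prime would contain $xy$. By \ref{T:curves} it would correspond to an extremal ray $\rho$ of $\tau$, with $\varphi(\rho)$ in the interior of $\sigma$. If $\rho$ is interior to the quadrant, then $\tau$ contains a neighbourhood of $\rho$, which contradicts extremality. If not, $v_\rho$ is the valuation of a curve of $Y'$ on which $u$ and $v$ vanish. This curve is contracted to $q$, so $\varphi(\rho)$ spans a ray of the subdivision, and cannot be interior to $\sigma$. This proves the claim.

By \ref{G:zmt} we get $A=B$, so that $A$ is toric. Moreover $u'$ and $v'$ are non-units of $A$ vanishing only on boundary curves, and on no common one. Therefore each vanishes on exactly one of the two boundary curves, which gives \ref{loc:curve}.
\end{proof}

\begin{lemma}
\label{lemm:newton}
Let $P$ be a regular germ of $K$ with a regular parameter $u$, and $A$ a germ of $L$ dominating $P$. Let $g\in L^\times$, and assume that the non-zero coefficients of its minimal polynomial over $K$ lie in $P^\times u^{\Zz}$. Then $g^b\in A^\times u^{\Zz}$ for some $b>0$. In particular $A$ contains $g$ or $g^{-1}$.
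\end{lemma}
\begin{proof}
Both $g$ and $g^{-1}$ are integral over $P[1/u]$, so $g$ is a unit of $A[1/u]$. Let $\omega_1,\dots,\omega_m$ be the valuations of the minimal primes of $uA$, scaled so that $\omega_l(u)=1$. As $A$ is normal, it suffices to show that $\omega_l(g)$ does not depend on $l$.

Write the minimal equation as $\sum_i a_ig^i=0$, keeping only the non-zero terms, with $a_i\in P^\times u^{n_i}$. If the $\omega_l(g)$ are not all equal, we may choose a rational number $r=a/b$, with $b>0$, lying strictly between two of them and such that the numbers $n_i+ir$ are pairwise distinct. The function $h=g^b/u^a$ then has both a zero and a pole on $\Spec A$. By Zariski's main theorem, the closure of its graph in $\Pp^1_A$ contains the whole closed fibre. A valuation $w$ of $L$ centred at the generic point of this fibre dominates $A$, and satisfies $w(h)=0$. The terms $a_ig^i$ have the pairwise distinct values $(n_i+ir)w(u)$, so their sum is not zero. This is a contradiction.
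\end{proof}

\begin{lemma}
\label{lemm:ray}
Let $R$ be a regular germ of $L$ with regular parameters $x,y$, dominated by a germ $A$ of a finite extension of $L$. Assume that $x^c/y^a\in A^\times$ for some $a,c>0$. Then $A$ dominates a regular germ $R'\supset R$ of $L$, having a regular parameter $x'$ such that $x$ and $y$ lie in $(R')^\times (x')^{\Zz}$.
\end{lemma}
\begin{proof}
Let $\rho$ be the ray spanned by $(a,c)$. We have $(x^iy^j)^a\in A^\times x^{ai+cj}$. Since $A$ is normal, it follows that $R_\rho\subset A$. By \ref{T:blowup}, we may take for $R'$ the localisation of $R_\rho$ dominated by $A$, and for $x'$ a local equation of $C_\rho$.
\end{proof}

\begin{lemma}
\label{lemm:key}
Let $A$ be a germ of $L$ satisfying the following conditions.
\begin{enumerate}[label=(\alph*), ref=(\alph*)]
\item \label{key:free} It dominates a regular germ $R$ of $L$ such that $\m R=x^eR$, for some regular parameter $x$ and some integer $e$.

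\item \label{key:same} Its exceptional primes all induce the same valuation ring of $K$.
\end{enumerate}
Then $A$ is toric, and has only one exceptional prime. If $A$ is singular, this prime defines a boundary curve.
\end{lemma}
\begin{proof}
A valuation ring of $L$ is dominated by no other local subring of $L$, and $A$ is not a valuation ring. Hence by \ref{R:union} we may choose $R$ in \ref{key:free} so that no iterated quadratic transform of $R$, other than $R$ itself, is also as in \ref{key:free}.

The exceptional primes of $A$ are the minimal primes of $xA$. Let $\omega_1,\dots,\omega_m$ be their valuations, scaled so that $\omega_l(x)=1$. Some element of $\m$ generates $\m R$, and it has the value $e$ for each $\omega_l$. In view of \ref{key:same}, we deduce that
\begin{equation}
\label{eq:same}
\omega_1(f)=\dots=\omega_m(f) \quad \text{for all } f\in K^\times.
\end{equation}

Complete $x$ to a system of regular parameters $x,y$ of $R$. Number the valuations so that $\omega_1(y)$ is the smallest of the $\omega_l(y)$, and write $\omega_1(y)=a/b$ in lowest terms, with $a\geq 0$ and $b>0$. Let $\tau$ be the cone spanned by $\rho=(b,a)$ and $(0,1)$. A monomial $x^iy^j$ of $R_\tau$ satisfies $j\geq 0$ and $bi+aj\geq 0$. So it lies in $A[1/x]$, and for each $l$ we have
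\[
\omega_l(x^iy^j)\geq i+ja/b\geq 0.
\]
Therefore $R_\tau\subset A$. Let $B$ be the localisation of $R_\tau$ dominated by $A$. It is a toric germ, and $C_\rho$ is the only curve of $\Spec B$ on which $x$ vanishes. It will thus suffice to prove that $A=B$.

The centre of $\omega_1$ on $B$ contains $x$, hence is either $\m_B$ or the generic point of $C_\rho$. Assume that it is $\m_B$. The element $t=y^b/x^a$ of $R_\tau$ satisfies $\omega_1(t)=0$, so it is a unit of $B$. Then $B$ is a localisation of $R_\tau[1/t]=R_\rho$. By \ref{T:blowup}, it is an iterated quadratic transform of $R$ in which $x$ is a unit times a power of a regular parameter. It differs from $R$ because $t\notin R^\times$. This contradicts the choice of $R$. Hence $\omega_1$ is a multiple of $v_\rho$.

Assume now that $A\neq B$. By \ref{G:zmt} some height one prime of $A$ contains $\m_B$, so that some $\omega_l$ is centred at $\m_B$. Choose a height one prime $\q$ of $B$ not containing $x$. Since $L/K$ is algebraic, there is a non-zero element $f\in \q\cap \Lambda$. Write $\omega_1(f)=c/d$ with $d>0$, and let $g=f^d/x^c$. On $\Spec B$, the function $g$ has order zero along $C_\rho$, has no pole elsewhere, and vanishes at $\q$. Thus $g\in \m_B$, and $\omega_l(g)>0$. But \eqref{eq:same} gives $\omega_l(g)=\omega_1(g)=0$. We conclude that $A=B$.
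\end{proof}

\section{Regular covers with toric quotient}
\label{sect:quotients}

\begin{theorem}
\label{th:quotient}
Let $X$ be an integral quasi-excellent scheme, and $L$ a finite normal extension of its function field, possibly inseparable. There is a projective birational morphism $\widetilde{X}\to X$, with $\widetilde{X}$ normal, such that over every point of codimension $\leq 2$ of $X$ the scheme $\widetilde{X}_L$ is regular and the local rings of $\widetilde{X}$ are toric.
\end{theorem}
\begin{proof}
In the local situation of \ref{conv:germs}, Proposition~\ref{prop:quotient} below and Lemma~\ref{lemm:ideal} give an $\m$-primary ideal whose normalised blow-up $V$ has toric singularities, and is such that $V_L$ is regular. These ideals are extended to $X$ exactly as in the proof of Theorem~\ref{th:jung}.
\end{proof}

\begin{corollary}
Let $G$ be a finite group acting faithfully on an integral regular quasi-projective surface $Y$ over a field. There is a sequence of blow-ups of orbits of closed points $\widetilde{Y}\to Y$ such that $\widetilde{Y}/G$ has toric singularities.
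\end{corollary}
\begin{proof}
Apply Theorem~\ref{th:quotient} to $X=Y/G$ and to the function field $L$ of $Y$, and let $\widetilde{Y}=\widetilde{X}_L$. The morphism $\widetilde{Y}\to Y$ is a composite of blow-ups of closed points. As it is equivariant, these points may be grouped into orbits.
\end{proof}

\begin{remark}
The normality of the extension cannot be omitted from Theorem~\ref{th:quotient}: already in characteristic zero, it may happen that no regular proper model of $L$ is finite over a model of the smaller field \cite{Cut-simult}. The next proposition shows that there is no local obstruction.
\end{remark}

\begin{proposition}
\label{prop:quotient}
In the notation of \ref{conv:germs}, let $L$ be any finite extension of $K$. There is a good model $Y$ of $L$, each of whose germs lies over a toric germ of $K$. It can be chosen so that $\Aut(L/K)$ acts on it.
\end{proposition}
\begin{proof}
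Let $X_0$ be a good model of $K$, and $Y_1$ an equivariant good model of $L$ mapping to $X_0$. Choose parameters at each node of the closed fibre of $Y_1$, and let $\Fc\subset K^\times$ be the set of non-zero coefficients of their minimal polynomials. Let $X_1$ be a good model of $K$, with an snc divisor $\Delta$ containing the closed fibre and all zeros and poles of the elements of $\Fc$. Let $\Gc\subset K^\times$ be a finite set containing a set of coordinates for $X_1$, and parameters at each node of $\Delta$.

Let $Y$ be obtained from $Y_1$ by blowing up all nodes of the closed fibre, and repeating this $N$ times. It is an equivariant good model. If $N$ is large, then at every node of its closed fibre, each $g\in \Gc$ is a unit times a monomial in the parameters, and $g$ or $g^{-1}$ is regular. Indeed, at a node of $Y_1$ we may write $g$ as a quotient of two finite sums as in \ref{conv:toric}. By \ref{T:blowup}, when $N$ is large the monomials occurring in these sums are totally ordered by divisibility at each node of $Y$ above it. We fix such an $N$, and consider a germ $R$ of $Y$.\\

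\emph{The germ $R$ is at a node}, with parameters $x',y'$. Let $x,y$ be the chosen parameters at the node of $Y_1$ below it. They are multiplicatively independent modulo $R^\times$. By Lemma~\ref{lemm:newton}, it follows that $R$ dominates no regular germ $P'$ of $K$ having a regular parameter $u'$ such that $\Fc\subset (P')^\times (u')^{\Zz}$.

By \ref{G:coord}, the ring $R$ dominates a germ $P$ of $X_1$, which must then be at a node of $\Delta$. Let $u,v\in \Gc$ be the parameters at that node, and write
\[
u\in R^\times (x')^a(y')^b \quad \text{and} \quad v\in R^\times (x')^c(y')^d.
\]
If $ad=bc$, then Lemma~\ref{lemm:ray} produces a germ $P'$ of the kind just excluded. So $(a,c)$ and $(b,d)$ span a two-dimensional cone $\tau$, and $R$ dominates the local ring $B$ of $P_\tau$ at its vertex. Up to units of $R$, the ideal $\m_B$ contains a power of $x'$ and a power of $y'$. By \ref{G:over}, the germ $R$ lies over the toric germ $B$.\\

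\emph{The germ $R$ is not at a node.} Then $\m R=uR=x^eR$, for some $u\in \m$ and some regular parameter $x$. Choose a height one prime $\q$ of $R$ not containing $x$, and a non-zero element $f\in \q\cap \Lambda$. Let $c$ be the order of $f$ along $x=0$. The element $h=f^e/u^c$ of $K$ lies in $\m_R$, and is not divisible by $x$. Let $B$ be the localisation of the integral closure of $\Lambda[h]$ in $K$ which is dominated by $R$. No height one prime of $R$ contains both $u$ and $h$, so $R$ lies over $B$ by \ref{G:over}. In particular $B$ has exactly one exceptional prime, and $B=R\cap K$ dominates a germ $P$ of $X_0$.

If $P$ is at a node of the closed fibre of $X_0$, then on $\Spec B$ both parameters vanish exactly along the exceptional prime, so that Lemma~\ref{lemm:ray} applies. Thus, whether or not $P$ is at a node, the germ $B$ satisfies the conditions of Lemma~\ref{lemm:key} for the trivial extension $K/K$. Hence $B$ is toric.
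\end{proof}

\section{Destackification of wild orbifold surfaces}
\label{sect:stacks}

\begin{theorem}
\label{th:stack}
Let $\Xc$ be a connected smooth separated Deligne--Mumford stack of dimension two, of finite type over an algebraically closed field, with trivial generic stabiliser.
\begin{enumerate}[label=(\roman*), ref=(\roman*)]
\item \label{st:rep} There is a representable proper morphism $\Xc'\to \Xc$, where $\Xc'$ is smooth and its coarse space has only cyclic quotient singularities.

\item \label{st:tame} There is a proper morphism $\Xc''\to \Xc$, where $\Xc''$ is a smooth algebraic stack with finite inertia whose coarse space is smooth. The relative stabilisers of this morphism are of the form $\mu_n$.
\end{enumerate}
Both morphisms are birational, and are isomorphisms over the complement of finitely many closed points of $\Xc$.
\end{theorem}
\begin{proof}
The coarse space $X$ of $\Xc$ is a normal algebraic space of dimension two \cite{KM}. Let $\Lambda$ be its henselian local ring at one of its finitely many singular points. By \cite[Lemma~2.2.3]{AV}, we have $\Xc\times_X\Spec \Lambda=[\Spec S/G]$, where $G$ is a finite group acting faithfully on a regular local ring $S$, and $\Lambda=S^G$. Let $L$ be the fraction field of $S$.

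The choice of an $\m$-primary ideal of $\Lambda$ at each singular point defines an ideal sheaf on $X$. Let $X'$ and $\Xc'$ be the normalised blow-ups of $X$ and $\Xc$ along this ideal and its inverse image. These constructions commute with henselisation. So if $V=X'\times_X\Spec \Lambda$, then $\Xc'\times_X\Spec \Lambda=[V_L/G]$. Since $V_L/G=V$, the coarse space of $\Xc'$ is $X'$. Choosing the ideals by Proposition~\ref{prop:quotient} and Lemma~\ref{lemm:ideal}, we obtain \ref{st:rep}.

For \ref{st:tame}, we choose the ideals by Proposition~\ref{prop:local} and Lemma~\ref{lemm:ideal}. Then $X'$ is smooth, and $\Xc'$ has finitely many singular points. Let $z$ be one of them, and $\Uc$ an open neighbourhood of $z$ containing no other. Choose an exceptional curve of $X'$ through the image of $z$, and let $D$ be its reduced preimage in $\Uc$. Consider the stack
\[
\Uc''=\Big[\Spec_{\Uc}\Big(\bigoplus_{i\in \Zz}\Oc_{\Uc}(iD)\Big)\Big/\Gm\Big].
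\]
Away from $z$ the divisor $D$ is Cartier, and $\Uc''\to \Uc$ is an isomorphism. Let $A$ be a local ring of $V_L$ above $z$. The morphism $\Spec A\to \Uc$ is a limit of \'etale morphisms, so the construction commutes with this base change. By Proposition~\ref{prop:local}~\ref{loc:curve}, the divisor $D$ pulls back to a boundary curve of the toric ring $A$. Lemma~\ref{lemm:cox} below shows that $\Uc''$ is regular, hence smooth. It also shows that $\Uc''\to \Uc$ is proper, has relative stabiliser $\mu_n$ over $z$, and is a coarse space morphism \'etale locally on $\Uc$. Gluing the stacks $\Uc''$ to the smooth locus of $\Xc'$, we obtain a stack $\Xc''$ as required, with coarse space $X'$.
\end{proof}

\begin{lemma}
\label{lemm:cox}
In the notation of \ref{conv:toric}, let $A$ be the local ring of $R_\tau$ at its vertex, and $C$ a boundary curve. The graded ring $\Rc=\bigoplus_{i\in \Zz}H^0(\Spec A,\Oc(iC))$ is regular. Moreover $[\Spec \Rc/\Gm]=[\Spec A'/\mu_n]$ for some integer $n$, where $A'$ is a finite $A$-algebra with ring of invariants $A$.
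\end{lemma}
\begin{proof}
Let $\rho,\rho'$ be the extremal rays of $\tau$, with $C=C_\rho$. A monomial is determined by its pair of values under $(v_\rho,v_{\rho'})$. Since $\rho'$ is primitive, these pairs form a lattice having a basis $(-q,1),(-n,0)$, with $n>0$. View the corresponding monomials as elements $s'\in \Rc_q$ and $\lambda\in \Rc_n$, and view $1$ as an element $s\in \Rc_1$. Then $\lambda$ is a unit of $\Rc$.

The $A$-module $\Rc_i$ is generated by the monomials with values $(\alpha,\beta)$, where $\alpha\geq -i$ and $\beta\geq 0$. Such a monomial equals $s^{\alpha+i}(s')^\beta\lambda^j$, where $\alpha=-q\beta-nj$. Thus $\Rc=A[s,s',\lambda^{\pm 1}]$, and $\m_A\subset (s,s')$ by \ref{T:vertex}. The elements $s^n\lambda^{-1}$ and $(s')^n\lambda^{-q}$ lie in $\m_A$. It follows that $\Rc$ is finite over $A[\lambda^{\pm1}]$, and that the ideals $(s,s')$ and $\m_A\Rc$ have the same radical. This radical has height two, by going-down.

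Now $\Rc/(s,s')$ is a non-zero graded quotient of $(A/\m_A)[\lambda^{\pm 1}]$, hence is equal to this regular ring. Therefore $\Rc$ is regular at the primes containing $(s,s')$. The rest of $\Spec \Rc$ is a $\Gm$-torsor over the punctured spectrum of $A$, and is also regular. Finally, as $\lambda$ is a unit of degree $n$, we may take $A'=\Rc/(\lambda-1)$.
\end{proof}

\begin{remark}
The stack $\Xc''$ is not Deligne--Mumford if one of the integers $n$ is divisible by the characteristic. In contrast with \cite{Bergh,BR}, we do not assert that the construction is functorial, or that it factors into root constructions and blow-ups with smooth centres.
\end{remark}

\end{document}
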